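# Bang's lemma without symmetry, and the affine plank conjecture up to a factor $d^{o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ambrus extended Bang's lemma to contact pairs. His theorem gives a covering inequality when the pairs satisfy a symmetry condition. We remove that condition at the cost of a subpolynomial factor: if finitely many convex sets cover a convex body $K\subset\mathbb R^d$, then their $K$-inradii sum to at least $\exp(-C\sqrt{\log d\,\log\log d})$. The best previous bound, even for planks, was $2/(1+\sqrt d)$. The main tool is a subgaussian form of Bang's lemma.

## 1. Introduction

For a convex body $K$ and a convex set $C$ in $\mathbb R^d$, put
$$r_K(C)=\sup\{\lambda\ge0:\ \lambda K+y\subset C\text{ for some }y\},\qquad r_K(\emptyset)=0 .$$
Ambrus [3, Conjecture 2] conjectured that $\sum_i r_K(C_i)\ge1$ whenever convex sets $C_1,\dots,C_n$ cover $K$. For planks this is Bang's affine plank conjecture [6]. For centrally symmetric $K$ it is a question of Kadets [9].

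The main theorem of [3] is a Bang lemma aimed at this conjecture. Let $W_1,\dots,W_n\subset\mathbb R^d\times\mathbb R^d$ be finite sets with $(0,0)\in\operatorname{conv}W_i$, and let $r_i>0$ and $x_i\in\mathbb R^d$. The theorem provides pairs $(u_i,v_i)\in W_i$ such that $x=\sum r_iu_i$ and $v=\sum r_iv_i$ satisfy the symmetrized inequalities
$$\tfrac12\big(\langle x,v_k\rangle+\langle u_k,v\rangle\big)-\langle x_k,v_k\rangle\ge r_k\langle u_k,v_k\rangle .$$
To obtain an uncovered point one needs instead
$$\langle x-x_k,v_k\rangle\ge r_k\langle u_k,v_k\rangle\qquad(k=1,\dots,n).\tag{1}$$
Ambrus deduces (1), and hence his conjecture, under the additional hypothesis that $\langle u,v'\rangle=\langle u',v\rangle$ for all $(u,v)\in W_i$ and $(u',v')\in W_j$ with $i\ne j$.

### Previous results

The constant $1$ is known in several special cases:

- planks covering a symmetric body (Ball [5]);
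- convex sets covering an ellipsoid (Kadets [9]);
- inductive partitions and planar partitions (Akopyan and Karasev [1]);
- coverings satisfying Ambrus's symmetry hypothesis [3].

For planks covering an arbitrary body, the best known bound is $2/(1+\sqrt d)$, proved in 2026 by Bakaev and Yehudayoff [4]. For arbitrary convex sets, the theorems of Kadets and John give $1/d$, or $1/\sqrt d$ if $K$ is symmetric. I know of no better order for that problem.

The preprint [10] claims the constant $1$ in general. However, the last step of its Lemma 4 chooses the maximizing variable after the minimizing vertex, which does not bound the required max–min. The later papers [2, 4] list the affine plank conjecture as open.

### New results

Write $\Delta(d)=\exp\big(C\sqrt{\log d\,\log\log d}\big)=d^{o(1)}$ for $d\ge3$, where $C$ is a sufficiently large absolute constant.

**Theorem 1.** *If convex sets $C_1,\dots,C_n$ cover a convex body $K$ in a space of dimension at most $d$, then*
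$$\sum_{i=1}^n r_K(C_i)\ge\frac1{\Delta(d)} .$$
*In particular, planks covering $K$ have total relative width at least $1/\Delta(d)$.*

**Theorem 2 (Bang's lemma without symmetry).** *Let $W_1,\dots,W_n\subset\mathbb R^d\times\mathbb R^d$ be finite sets with $(0,0)\in\operatorname{conv}W_i$. Let $K$ be the convex hull of the first coordinates of all their pairs. For any $r_i>0$ and $x_i\in\mathbb R^d$ there are a point $x\in2\Delta(d)\big(\sum_ir_i\big)K$ and pairs $(u_k,v_k)\in W_k$ satisfying (1).*

Under his symmetry hypothesis, Ambrus obtains $x\in(\sum r_i)K$. Theorems 1 and 2 need no such hypothesis, and their loss is independent of $n$ and grows more slowly than any power of $d$. The improvement is asymptotic: I do not prove the conjectured constant $1$.

*Proof of Theorem 2 from Theorem 1.* Note that $0\in K$. If $K=\{0\}$, take $x=0$ and use that the second coordinates of $W_k$ have $0$ in their convex hull.

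Otherwise $K$ is a convex body in its linear span $E$. Put
$$C_k=\{x\in E:\ \langle x-x_k,v\rangle<r_k\langle u,v\rangle\text{ for all }(u,v)\in W_k\},$$
and let $h_K\ge0$ be the support function of $K$. If $\lambda K+y\subset C_k$, then $\lambda h_K(v)+\langle y-x_k,v\rangle<r_kh_K(v)$ for every $(u,v)\in W_k$. Averaging with weights for which the $v$'s have mean zero gives $\lambda<r_k$. Thus $r_K(C_k)\le r_k$. By Theorem 1, the sets $C_k$ do not cover $2\Delta(d)(\sum r_i)K$. ∎

### Method

Section 2 finds a subgaussian random point that avoids given planks, after a small correction. Section 3 places this point in $K$. Section 4 reduces convex sets to planks by random sampling.

The use of a controlled random walk is inspired by discrepancy theory, for example [7]. Lemma 4 rests on a discrete form of Tanaka's formula. The change of Euclidean structure in Section 3 is a regularized version of Ball's symmetrization [5]; see [2] for another variational form of it.

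### Conventions

We identify linear functionals with vectors, and $|\cdot|$ is the Euclidean norm. For matrices, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Hilbert–Schmidt norm and inner product. Positive semidefinite matrices have nonnegative inner products, and $0\preceq M\preceq N$ implies $\|M\|\le\|N\|\le\operatorname{tr}N$. "Large" means larger than an absolute constant.

For a square matrix $A$, a random vector $Y$ is *$A$-subgaussian* if $\mathbb E e^{\langle Y,z\rangle}\le2e^{|A^Tz|^2/2}$ for all $z$. In that case
$$\mathbb P\big(|\langle Y,z\rangle|>t|A^Tz|\big)\le4e^{-t^2/2}\qquad(t\ge0).\tag{2}$$

Besides the martingale maximal inequalities, we use two standard results.

- *John's theorem.* Every convex body in $\mathbb R^d$ has an affine image $K$ with $B\subset K\subset dB$, where $B$ is the Euclidean unit ball.
- *Gaussian concentration* [8, Theorem 5.5]. If $G\sim N(0,v)$ and $F$ is $1$-Lipschitz, then $\mathbb Ee^{\lambda(F(G)-\mathbb EF(G))}\le e^{\lambda^2v/2}$ for all real $\lambda$.

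## 2. A subgaussian Bang lemma

**Theorem 3.** *Let $D\ge d$ be large. Consider finitely many planks $\{x\in\mathbb R^d:|\langle x,u_i\rangle-\beta_i|\le w_i\}$ with $|u_i|=1$ and $w_i>0$. Put*
$$\omega=\sum_iw_i,\qquad S=\sum_iw_iu_iu_i^T,\qquad\widehat S=S+\frac\omega D\,\mathrm{Id}.$$
*There are a number $1\le\Gamma\le\exp(O(\sqrt{\log D\log\log D}))$, depending only on $D$, and a $\Gamma\widehat S$-subgaussian random vector $X$ with the following property. Almost surely, the closed ball of radius $\omega/D$ about $X$ is not covered by the given planks together with any finite family of extra planks of total half-width at most $\omega D^{-7}$.*

By scaling, assume $\omega=1$. Put $L=\log D$, $\Lambda=L^6$ and $g_i(y)=\langle y,u_i\rangle-\beta_i$.

### 2.1. A one-dimensional estimate

The first lemma bounds the total length of the steps that a martingale takes near zero.

**Lemma 4.** *Let $\xi_0,\dots,\xi_T$ be an adapted real process with $\xi_0$ constant. Suppose that, given the past, $\xi_t-\xi_{t-1}$ has law $N(0,v_t)$, and that $V=\sum_tv_t\le D^3$. Let $s_t\ge0$ be predictable, with*
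$$|\xi_{t-1}|\le s_t\le\sqrt{v_t}\quad\text{whenever }s_t>0 .$$
*Put $N=\sum_ts_t$. Let $R=\max(N,|\xi_0|)$ if $N>0$, and $R=0$ otherwise. Then*
$$\mathbb E\big[R\,\mathbf 1\{R>L\sqrt V\}\big]\le D^{-6}.$$

*Proof.* Consider the martingales
$$Y_t=\xi_t-\xi_0,\qquad Z_t=\sum_{j\le t}\big(|\xi_j|-\mathbb E[\,|\xi_j|\mid\mathcal F_{j-1}]\big),$$
and put $H=\max_t\max(|Y_t|,|Z_t|)$. For a standard normal $\gamma$,
$$\mathbb E|a+\sqrt v\gamma|-|a|=2\,\mathbb E(\sqrt v\gamma-|a|)_+ .$$
This is nonnegative, and it is at least $\sqrt v/7$ when $|a|\le\sqrt v$. Summing over the steps gives
$$N/7\le|\xi_T|-|\xi_0|-Z_T\le2H.$$
If some $s_t>0$, then $|\xi_0|\le s_t+H\le15H$. Hence $R\le15H$.

By Gaussian concentration, $\exp(\lambda Z_t-\frac{\lambda^2}2\sum_{j\le t}v_j)$ is a supermartingale, and the same holds for $Y_t$. The maximal inequality therefore gives
$$\mathbb P(H\ge h,\ V\le a^2)\le4e^{-h^2/(2a^2)}\qquad(a,h>0).$$
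Let $\mathcal E$ be the event $15H>L\max(\sqrt V,D^{-7})$. On $\mathcal E$ we have $V\le a^2$ and $H>La/30$ for one of at most $13L$ numbers $a=2^jD^{-7}$. So $\mathbb P(\mathcal E)\le52Le^{-L^2/1800}$.

Doob's inequality gives $\mathbb EH^2\le8D^3$. Outside $\mathcal E$, the inequality $R>L\sqrt V$ forces $R\le LD^{-7}$. The expectation in the lemma is thus at most
$$LD^{-7}+15\big(8D^3\,\mathbb P(\mathcal E)\big)^{1/2}\le D^{-6}$$
for large $D$. ∎

### 2.2. Moves and stability

Let $J=\lfloor\log_2D\rfloor+1\le2L$ and $\sigma_k=2^{1-k}$. For $1\le k<J$, let $\Pi_k$ be the spectral projection of $S$ for $(\sigma_k/2,\sigma_k]$. Let $\Pi_J$ be the one for $[0,\sigma_J]$. Since $\sigma_J<2/D$,
$$\sum_k\Pi_k=\mathrm{Id},\qquad\Pi_kS\Pi_k\preceq\sigma_k\Pi_k,\qquad\sigma_k^2\Pi_k\preceq4\widehat S^2 .$$
We use the notation $u_i,w_i,g_i$ for extra planks too, but $S$ and the $\Pi_k$ always come from the original planks. For a set $I$ of indices put
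$$U_{k,i}=(\Pi_ku_i)(\Pi_ku_i)^T,\qquad S_{k,I}=\sum_{i\in I}w_iU_{k,i},\qquad w(I)=\sum_{i\in I}w_i .$$

A *$\kappa$-move at $y$* is a triple $(k,s,I)$ with $s>0$, $I\neq\emptyset$ and
$$|g_i(y)|\le s\le\kappa\langle S_{k,I}u_i,u_i\rangle\qquad\text{for all }i\in I.$$
Its *size* is $s\|S_{k,I}\|$, which is at most $\kappa\,w(I)^2$. To *perform* the move is to add to $y$ a fresh centred Gaussian vector with covariance $\kappa sS_{k,I}$.

If $I$ contains only original indices, then $S_{k,I}\preceq\sigma_k\Pi_k$ and $s\le\kappa\sigma_k$. Hence
$$\kappa sS_{k,I}\preceq4\kappa^2\widehat S^2.\tag{3}$$

Call $y$ *$(\kappa,\theta)$-stable* if every $\kappa$-move at $y$ that uses only original indices has size less than $\theta$.

The key lemma says that a long cascade of moves is unlikely unless one large move, with a larger $\kappa$, was available at the start.

**Lemma 5.** *Let $1\le\kappa\le D/\Lambda$ and $D^{-3}\le\theta\le D$, and let $y_0$ be $(\Lambda\kappa,\theta)$-stable. Fix a finite, possibly empty, family of extra planks of total half-width at most $D^{-7}$. Starting at $y_0$, perform a bounded number of $\kappa$-moves $(k_t,s_t,I_t)$, where each choice and the decision to stop depend only on the past. Then $M=\sum_ts_tS_{k_t,I_t}$ satisfies*
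$$\mathbb P(\|M\|>\Lambda\theta)\le1/D.$$

*Proof.* The norms of the partial sums are nondecreasing, so we may stop as soon as one exceeds $\Lambda\theta$. Each move has size at most $4\kappa$. Therefore
$$V_i:=\kappa\langle Mu_i,u_i\rangle\le\kappa(\Lambda\theta+4\kappa)\le D^3.$$
Let $y_t$ be the position after $t$ moves. For each $i$, Lemma 4 applies to $\xi_t=g_i(y_t)$ and the numbers $s_t\mathbf 1\{i\in I_t\}$, with total variance $V_i$. Let $R_i$ be the resulting variable. Since $R_i\ge\sum_{t:\,i\in I_t}s_t$,
$$M\preceq\sum_k\sum_iw_iR_iU_{k,i}.\tag{4}$$

Call $i$ *exceptional* if it is an extra index or if $R_i>L\sqrt{V_i}$. Lemma 4 gives $\mathbb ER_i\le LD^{3/2}+D^{-6}\le D^2/2$ for every $i$. Hence
$$\mathbb E\sum_{i\text{ exceptional}}w_iR_i\le D^{-6}+D^{-7}\cdot D^2/2\le D^{-5}.$$
With probability at least $1-1/D$ this sum is at most $D^{-4}$. Fix such an outcome, and suppose that $\|M\|>\Lambda\theta$. We shall contradict the stability of $y_0$.

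For each power of two $s\in[D^{-4},D^2]$, let $I(s)$ be the set of non-exceptional $i$ with $s/2<R_i\le s$. There are at most $9L$ such $s$. All remaining non-exceptional indices have $R_i<D^{-4}$. Put
$$\nu=\max_{k,s}\ s\|S_{k,I(s)}\|.$$
Since $\sum_k\operatorname{tr}U_{k,i}=1$, (4) gives
$$\|M\|\le18L^2\nu+2D^{-4}\le18L^2\nu+\theta.$$
As $\|M\|>L^6\theta$, it follows that $\nu\ge2\theta$ and $\|M\|\le19L^2\nu$.

Fix $k,s$ attaining $\nu$, and put $I=I(s)$. The matrix $M$ is block diagonal with respect to the $\Pi_l$. So for $i\in I$,
$$s^2/4\le R_i^2\le L^2V_i=L^2\kappa\sum_l\langle M,U_{l,i}\rangle .$$
Multiply by $sw_i$ and sum over $i\in I$:
$$\frac{s^3w(I)}4\le L^2\kappa\sum_l\langle M,sS_{l,I}\rangle\le L^2\kappa J\|M\|\nu\le38L^5\kappa\,s^2\|S_{k,I}\|^2 .$$
For large $D$ this yields
$$s\,w(I)\le\tfrac14\Lambda\kappa\|S_{k,I}\|^2.\tag{5}$$

We now prune $I$, as one does to find a subgraph of large minimum degree. Start with $I'=I$. While some $i\in I'$ has $\langle S_{k,I'}u_i,u_i\rangle<s/(\Lambda\kappa)$, delete it. This lowers $\|S_{k,I'}\|^2$ by at most
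$$2w_i\langle S_{k,I'}u_i,u_i\rangle\le2w_is/(\Lambda\kappa).$$
By (5), the final set satisfies $\|S_{k,I'}\|^2\ge\frac12\|S_{k,I}\|^2$. In particular it is nonempty.

Every $i\in I'$ has $R_i>0$, so $|g_i(y_0)|\le R_i\le s$. Thus $(k,s,I')$ is a $\Lambda\kappa$-move at $y_0$ using only original indices. Its size is at least $\nu/\sqrt2>\theta$, a contradiction. ∎

### 2.3. Proof of Theorem 3

Put $p=\lceil\sqrt{L/\log L}\,\rceil$, and for $0\le j\le p$ let
$$\kappa_j=\Lambda^{p+2-j},\qquad\theta_j=D^{1-4j/p}.$$
For large $D$ we have $\kappa_0<D=\theta_0$, so every point is $(\kappa_0,\theta_0)$-stable.

**The walk.** Start at $0$ and run phases $j=1,\dots,p$, using the original planks only. Phase $j$ begins at a $(\kappa_{j-1},\theta_{j-1})$-stable point, with $M=0$. While the current point is not $(\kappa_j,\theta_j)$-stable, choose a $\kappa_j$-move $(k,s,I)$ of size at least $\theta_j$. If $\|M+sS_{k,I}\|>\Lambda\theta_{j-1}$, abort the whole walk. Otherwise perform the move and add $sS_{k,I}$ to $M$.

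To be definite, take the first suitable $(k,I)$ in a fixed order, with the largest admissible $s$. The law of the walk is then a measurable function of the offsets $\beta_i$.

The squared sizes of the moves performed in a phase sum to at most $\|M\|^2$. So each phase performs at most $(\Lambda\theta_{j-1}/\theta_j)^2=\Lambda^2D^{8/p}$ moves. By (3), the conditional covariances of all the steps sum to at most $\Gamma^2\widehat S^2$, where
$$\Gamma^2=4p\,\kappa_0^2\Lambda^2D^{8/p},\qquad\log\Gamma=O(p\log L+L/p)=O(\sqrt{L\log L}).$$
The exponential supermartingale now shows that the final position $Y$ satisfies
$$\mathbb Ee^{\langle Y,z\rangle}\le e^{\Gamma^2|\widehat Sz|^2/2}.$$

Apply Lemma 5 to each phase, conditionally on its starting point and with the rejected move, if any, included. The walk aborts with probability at most $p/D\le1/2$. Let $X$ be $Y$ conditioned on not aborting. Then $X$ is $\Gamma\widehat S$-subgaussian, and it is $(\Lambda^2,D^{-3})$-stable.

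**The final correction.** Fix a value of $X$ and any admissible family of extra planks. Run one more phase from $X$, with $\kappa=\Lambda$ and abort threshold $\Lambda D^{-3}$, using the following moves. While the current point lies in some plank $i$, original or extra, choose $k$ with $|\Pi_ku_i|^2\ge1/J$ and use $(k,w_i,\{i\})$. This is a $\Lambda$-move because $\Lambda\ge J^2$. Its size is at least $\min_iw_i^2/J$, so the phase has bounded length.

By Lemma 5, this phase aborts with probability at most $1/D$. Its expected squared displacement is
$$\Lambda\,\mathbb E\operatorname{tr}M\le\Lambda\sqrt d\cdot\Lambda D^{-3}\le\Lambda^2D^{-5/2}.$$
So the displacement exceeds $1/D$ with probability at most $\Lambda^2D^{-1/2}$. For large $D$, some outcome neither aborts nor ends farther than $1/D$ from $X$. Its endpoint is the required uncovered point. ∎

## 3. Placing the random point in a convex body

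From now on $d$ is large and $B\subset K\subset dB$. The gauge $\|x\|_K=\min\{t\ge0:x\in tK\}$ is subadditive and at most $|x|$. Take $\Gamma$ from Theorem 3 with $D=d^6$, and put
$$h=\sqrt{2\log d},\qquad\Gamma_1=5(2h+4)\Gamma=\exp\big(O(\sqrt{\log d\log\log d})\big).$$

**Proposition 6.** *Let $1/d\le W\le1$. Take finitely many functionals $\varphi_i$, points $p_i\in K$ with $\varphi_i(p_i)=1$, and numbers $w_i>0$ with $\sum w_i\le W$. There are a matrix $A$ and a point $o$ with the following properties.*

*(a) Every $A$-subgaussian vector $Y$ satisfies $\mathbb E\|o+Y\|_K\le\Gamma_1W$.*

*(b) For any offsets $\beta_i$ there is an $A$-subgaussian vector $X$, with law measurable in the offsets, such that the following holds almost surely. The closed ball of radius $d^{-3}$ about $X$ is not covered by the planks $\{|\varphi_i-\beta_i|\le w_i\}$ together with any finite family of planks of total Euclidean half-width at most $d^{-50}$.*

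*Proof.* Add the $d$ triples $(\varphi,p,w)=(e_j,e_j,W/d)$, with offset $0$. Now $\sum w_i\le2W$, and $\Omega=\sum w_ip_ip_i^T$ satisfies $d^{-2}\mathrm{Id}\preceq\Omega\preceq2d^2\mathrm{Id}$.

**The Euclidean structure.** For positive definite $G$, Cauchy–Schwarz gives $1\le\langle G^{-1}\varphi_i,\varphi_i\rangle\langle Gp_i,p_i\rangle$. Hence
$$\sum_i\frac{w_i}{\langle G^{-1}\varphi_i,\varphi_i\rangle}\le\operatorname{tr}(G\Omega).\tag{6}$$
The function
$$G\mapsto\sum_i\frac{w_i}{\langle G^{-1}\varphi_i,\varphi_i\rangle}-2\operatorname{tr}(G\Omega)+\log\det G$$
is therefore at most $\log\det G-\operatorname{tr}(G\Omega)$, so it attains its maximum at a positive definite $G$. For this $G$ put
$$T=G^{-1/2},\qquad\alpha_i=|T\varphi_i|,\qquad u_i=T\varphi_i/\alpha_i,\qquad H=\sum_iw_i\alpha_i^{-2}u_iu_i^T .$$
The gradient vanishes at $G$, which says that $\sum_iw_i\alpha_i^{-4}G^{-1}\varphi_i\varphi_i^TG^{-1}+G^{-1}=2\Omega$. Equivalently,
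$$T(H+\mathrm{Id})T=2\Omega.\tag{7}$$
By (7) and (6), $\operatorname{tr}H+d=2\operatorname{tr}(G\Omega)\ge2\operatorname{tr}H$, so $\operatorname{tr}H\le d$. Hence $T^2\preceq2\Omega\preceq(d+1)T^2$, and in particular $d^{-2}\mathrm{Id}\preceq T\preceq d^2\mathrm{Id}$.

**Proof of (b).** The preimages of our planks under $T$ have unit normals $u_i$ and half-widths $w_i/\alpha_i$. Apply Theorem 3 to them with $D=d^6$. Their total half-width $\omega$ satisfies
$$d^{-3}\le\omega\le\sqrt{2W\operatorname{tr}H}\le\sqrt{2Wd}\le d,$$
where the lower bound comes from the added triples.

Put $A=\Gamma T\widehat S$, which does not depend on the offsets. Let $X$ be the image under $T$ of the vector given by Theorem 3. Then $X$ is $A$-subgaussian. The map $T$ sends a ball of radius $\omega/D$ into a ball of radius $d^{-3}$. Planks of total half-width at most $d^{-50}$ have preimages of total half-width at most $d^{-48}\le\omega D^{-7}$. This proves (b).

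**Proof of (a).** Write $S=FE^T$, where $F$ has columns $\sqrt{w_i}\,u_i/\alpha_i$ and $E$ has columns $\sqrt{w_i}\,u_i$. Then $FF^T=H$ and $\|E\|^2\le2W$. By (7), both $\Omega^{-1/2}TF$ and $\Omega^{-1/2}T$ have operator norm at most $\sqrt2$. Thus
$$\|\Omega^{-1/2}A\|\le\Gamma\Big(2\sqrt W+\frac\omega D\sqrt{2d}\Big)\le3\Gamma\sqrt W .$$
Let $\tau_i=|A^T\Omega^{-1}p_i|$. Then $\sum w_i\tau_i^2=\|\Omega^{-1/2}A\|^2\le9\Gamma^2W$, so Cauchy–Schwarz gives $\sum w_i\tau_i\le5\Gamma W$. Define $o=h\sum w_i\tau_ip_i$.

We have $Y=\sum w_i\lambda_ip_i$ with $\lambda_i=\langle Y,\Omega^{-1}p_i\rangle$. Split $\lambda_i$ into its truncation to $[-h\tau_i,h\tau_i]$ and a remainder. Since $p_i\in K$ and $|p_i|\le d$,
$$\|o+Y\|_K\le\sum_iw_i\big(2h\tau_i+d\,(|\lambda_i|-h\tau_i)_+\big).$$
By (2), $\mathbb E(|\lambda_i|-h\tau_i)_+\le4\tau_ie^{-h^2/2}=4\tau_i/d$. So $\mathbb E\|o+Y\|_K\le(2h+4)\cdot5\Gamma W=\Gamma_1W$. ∎

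## 4. Proof of Theorem 1

Replacing $K$ by $K\times[0,1]^k$ and $C_i$ by $C_i\times\mathbb R^k$ preserves the inradii. After adjusting $C$, we may therefore assume that the dimension equals $d$ and is large. By John's theorem, assume $B\subset K\subset dB$. Put
$$m=\lceil(\log d)^2\rceil,\quad q=8m^2,\quad\eta=\frac1{1600m^4},\quad\varepsilon=d^{-3},\quad W=\frac1{50m\Gamma_1}.$$
Then $1/d\le W\le1$ and $\eta W\ge1/\Delta(d)$. Suppose that $\sum r_K(C_i)<\eta W$. We find a point of $K$ outside all the $C_i$.

Discard the sets that miss $K$, and replace the others by $\overline{C_i\cap K}+\delta K$ for a small $\delta>0$. This increases each inradius by at most $\delta$. So we may assume that the $C_i$ are convex bodies and that $r_i=r_K(C_i)>0$ satisfy $\sum r_i\le\eta W$.

### 4.1. Contact pairs and flat sets

Fix $i$, write $r=r_i$, and choose a translate $x_i+rK\subset C_i$. Since $r$ is maximal, $0$ lies in the convex hull of the common outer unit normals of these two bodies. Otherwise a small translation would move $x_i+rK$ into the interior of $C_i$.

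By Carathéodory's theorem and rescaling, there are at most $d+1$ common outer normals $\varphi_a$, points $p_a\in K$ and probability weights $\mu_a$ such that
$$\max_K\varphi_a=\varphi_a(p_a)=1,\qquad\sum_a\mu_a\varphi_a=0.$$
We call the indices $a$ *letters*; they depend on $i$. Note that $1/d\le|\varphi_a|\le1$. The affine functions $f_a(x)=\varphi_a(x-x_i)-r$ satisfy
$$f_a\le0\text{ on }C_i,\qquad\sum_a\mu_af_a\equiv-r.\tag{8}$$
For a letter with $\mu_a\ge1/(d+1)$, this gives $-(d+1)r\le f_a\le0$ on $C_i$. Thus
$$C_i\text{ lies in a plank of Euclidean half-width at most }d^2r_i.\tag{9}$$

Define the seminorm $\|x\|_i=\sum_a\mu_a|\varphi_a(x)|$. Call $C_i$ *flat* if $\|p\|_i\ge\eta$ for some $p\in K$. In that case consider
$$\|p\|_i^{-1}\sum_a\mu_a\operatorname{sgn}(\varphi_a(p))f_a.$$
By (8), this affine function has absolute value at most $r_i/\eta$ on $C_i$. Its linear part equals $1$ at $p$.

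The flat sets therefore lie in planks to which Proposition 6 applies, with $w_i=r_i/\eta$. Let $A$ and $o$ be the resulting matrix and point.

Let $\gamma,\gamma'$ be independent standard Gaussian vectors. Put $g=mA\gamma+\gamma'/d$, and for a functional $\psi$ let
$$|\psi|_*^2=\mathbb E\,\psi(g)^2=m^2|A^T\psi|^2+|\psi|^2/d^2 .$$
By (2), every $A$-subgaussian $X$ satisfies
$$\mathbb P\big(|\psi(X)|>|\psi|_*/4\big)\le4e^{-m^2/32}.\tag{10}$$

### 4.2. Two types of non-flat sets

Let $C_i$ be non-flat, so that $\|p\|_i<\eta$ on $K$. A *random tuple* consists of independent letters with law $\mu$. Call a tuple $(a_l)$ *separated* if
$$\sum_{l\ne l'}|\varphi_{a_l}(p_{a_{l'}})|\le\tfrac12 .$$
For a random tuple of length at most $q$, the expectation of this sum is at most $q^2\eta=1/25$. So the tuple is separated with probability at least $1/2$.

Put $r'=\max(r,\varepsilon)$ and $\rho=48mr'$. Call an $m$-tuple *free* if
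$$\Big|\sum_lc_l\varphi_{a_l}\Big|_*\ge\rho\max_l|c_l|\qquad\text{for all }c\in\mathbb R^m.$$
Say that $C_i$ has *type I* if a random $m$-tuple is free with probability at least $1/2$, and *type II* otherwise.

A set of type II has $r'=r$. To see this, suppose $r<\varepsilon$ and take a separated $m$-tuple. If $\max_l|c_l|=|c_j|=1$, then $\psi=\sum c_l\varphi_{a_l}$ satisfies $|\psi(p_{a_j})|\ge1/2$. Hence $|\psi|_*\ge1/(2d^2)\ge48m\varepsilon=\rho$. So every separated $m$-tuple is free, and $C_i$ has type I.

### 4.3. The random point

For each set of type II, draw a random $q$-tuple $(b_1,\dots,b_q)$ of its letters, conditioned to be separated. Do this independently for different sets, and independently of $g$. Put
$$y_i=200m^2r_i\sum_{l=1}^qp_{b_l}.$$
Since $200m^2q=1/\eta$, we have
$$\|y_i\|_K\le r_i/\eta,\qquad\|y_i\|_i\le r_i,\qquad\varphi_{b_l}(y_i)\ge100m^2r_i\quad(1\le l\le q).\tag{11}$$

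Let $y$ be the sum of the $y_i$, and put $x_0=(m+1)o+y+g$. Given all the choices so far, draw $X$ from Proposition 6(b) for the planks of the flat sets translated by $-x_0$. The vector $X$ is $A$-subgaussian conditionally, hence also unconditionally. Set $x=x_0+X$.

Subadditivity gives
$$\|x\|_K\le m\|o+A\gamma\|_K+\|o+X\|_K+|\gamma'|/d+\|y\|_K.$$
By Proposition 6(a) and (11),
$$\mathbb E\|x\|_K\le(m+1)\Gamma_1W+d^{-1/2}+W\le1/10.\tag{12}$$

**Lemma 7.** *For each non-flat $C_i$, the event $\mathcal E_i=\{\operatorname{dist}(x,C_i)\le\varepsilon\}$ has probability at most $4\cdot2^{-m}$.*

*Proof.* On $\mathcal E_i$ we have $f_a(x)\le r'$ for every letter $a$. By (8),
$$\sum_a\mu_a|f_a(x)|=r+2\sum_a\mu_af_a(x)_+\le3r'.\tag{13}$$

**Type I.** Fix a free tuple $(a_1,\dots,a_m)$. Choose a $|\cdot|_*$-orthonormal basis $\psi_j=\sum_lc_{jl}\varphi_{a_l}$, $1\le j\le m$, of the span of its functionals. Freeness gives $|c_{jl}|\le1/\rho$. Put $F_j=\sum_lc_{jl}f_{a_l}$. If
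$$\sum_l|f_{a_l}(x)|\le12mr',\tag{14}$$
then $|F_j(x)|\le1/4$ for all $j$. In that case either $|\psi_j(X)|>1/4$ for some $j$, or $|F_j(x_0)|\le1/2$ for all $j$.

Given $y$, the variables $F_j(x_0)$ are independent Gaussians of variance $1$. Together with (10), this bounds the probability of (14) by
$$4me^{-m^2/32}+(2\pi)^{-m/2}\le2^{-m}.$$
On $\mathcal E_i$, (13) and Markov's inequality show that the free tuples satisfying (14) have $\mu^{\otimes m}$-measure at least $1/2-1/4$. Fubini's theorem gives $\mathbb P(\mathcal E_i)\le4\cdot2^{-m}$.

**Type II.** Here $r'=r$. The vector $X$ depends on the sampled letters $b_l$, so we need an estimate that is uniform over the likely values of $X$.

Call an $m$-tuple *reducible* if some functional
$$\psi=\varphi_{a_1}+\sum_{l\ge2}c_l\varphi_{a_l},\qquad|c_l|\le1,$$
has $|\psi|_*<\rho$. Fix one such $\psi$ for each reducible tuple. Let $\mathcal T$ be the set of vectors at which all these functionals have absolute value at most $\rho/4=12mr$. By (10),
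$$\mathbb P(X\notin\mathcal T)\le4(d+1)^me^{-m^2/32}\le2^{-m}.\tag{15}$$

Every non-free tuple becomes reducible when a suitable entry is swapped with the first. So a random tuple is reducible with probability at least $1/(2m)$. Let $\mathcal D$ be the set of letters $a$ for which $(a,a_2,\dots,a_m)$ is reducible with probability at least $1/(4m)$ over random $a_2,\dots,a_m$. Then $\mu(\mathcal D)\ge1/(4m)$.

Condition on $z_0=x_0-y_i$, which is independent of $(b_1,\dots,b_q)$. Put
$$\mathcal Z=\Big\{z\in z_0+\mathcal T:\ \sum_a\mu_a|f_a(z)|\le4r\Big\},$$
$$\mathcal G=\{a:\ |f_a(z)|\le88m^2r\text{ for all }z\in\mathcal Z\}.$$
We claim that $\mu(\mathcal G)\ge1/(8m)$.

This is clear if $\mathcal Z$ is empty. Otherwise fix $z_*\in\mathcal Z$, take any $z\in\mathcal Z$, and put $v=z-z_*$. Then $\|v\|_i\le8r$, and every reducible tuple $(a,a_2,\dots,a_m)$ gives
$$|\varphi_a(v)|\le24mr+\sum_{l\ge2}|\varphi_{a_l}(v)|.$$
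For $a\in\mathcal D$, averaging over the reducible tuples that begin with $a$ yields
$$|\varphi_a(v)|\le24mr+4m\cdot m\cdot8r\le56m^2r.$$
Moreover, $|f_a(z_*)|\le32mr$ outside a set of letters of measure at most $1/(8m)$. All letters of $\mathcal D$ outside this set belong to $\mathcal G$. This proves the claim.

Now suppose that $\mathcal E_i$ occurs and $X\in\mathcal T$. By (11) and (13), the point $z=x-y_i=z_0+X$ lies in $\mathcal Z$. For every $l$,
$$f_{b_l}(z)=f_{b_l}(x)-\varphi_{b_l}(y_i)\le r-100m^2r<-88m^2r.$$
So none of the $b_l$ lies in $\mathcal G$. The set $\mathcal G$ depends only on $z_0$, and conditioning on separation at most doubles probabilities. Hence this has probability at most
$$2\Big(1-\frac1{8m}\Big)^{8m^2}\le2e^{-m}.$$
Adding (15) completes the proof. ∎

### 4.4. Conclusion

For every non-flat $C_i$ for which $\mathcal E_i$ occurs, take a plank as in (9). By Lemma 7, the expected total half-width of these extra planks is at most $4\cdot2^{-m}d^2\le d^{-51}$. So their total half-width is at most $d^{-50}$ with probability at least $1-1/d$. By (12), $\|x\|_K\le1/2$ with probability at least $4/5$.

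Fix an outcome with both properties for which Proposition 6(b) holds. There is then a point $x'$ with $|x'-x|\le\varepsilon$ that lies neither in the planks of the flat sets nor in the extra planks. Every remaining $C_i$ is at distance more than $\varepsilon$ from $x$, so it also misses $x'$. Finally, $\|x'\|_K\le1/2+\varepsilon<1$.

Thus $x'\in K$ is uncovered. Every covering of $K$ therefore satisfies $\sum_ir_K(C_i)\ge\eta W\ge1/\Delta(d)$. ∎
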